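# Complete Ricci flows from three-manifolds with nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete three-manifold with nonnegative Ricci curvature is the initial condition of a complete Ricci flow. No upper curvature bound and no noncollapsing are assumed. This settles the three-dimensional case of a conjecture of Topping. We also obtain a sharp lower bound for the existence time. The proof takes place in the Ricci flow spacetimes of Kleiner and Lott, where we exclude bad worldlines by a distance estimate that holds under arbitrary collapse.

## 1. Introduction

Topping conjectured that every complete three-manifold with $\mathrm{Ric}\ge0$ admits a complete Ricci flow for a short time; see [T2] and [CM, Conjecture 1.1]. The compact case is due to Hamilton. We prove the noncompact case.

**Theorem A.** *Let $(M,g_0)$ be a complete connected noncompact three-manifold with $\mathrm{Ric}\ge 0$, and put*
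$$T_0=\frac1{16\pi}\,\sup_{x\in M,\ r>0}\frac{\operatorname{vol}B_{g_0}(x,r)}{r}\in(0,\infty].$$
*There is a smooth Ricci flow $g_t$ on $M\times[0,T_0)$, starting at $g_0$, such that every $g_t$ is complete and has $\mathrm{Ric}\ge0$.*

In particular, the flow exists for all time if the volume growth is superlinear. The constant $1/16\pi$ is optimal: the complete flow from the round cylinder $S^2\times\mathbb R$ is unique [Ch] and ends at time $T_0$.

### Previous results

Shi [Sh] constructed a complete flow when the curvature is bounded. Without that assumption, the conjecture was known in the following cases.

- The sectional curvature is nonnegative (Cabezas-Rivas and Wilking [CW], who also determined the existence time in this case).
- Unit balls have volume uniformly bounded below (Hochard [Ho], Simon and Topping [ST2]).
- The Ricci curvature is pinched (Lee and Topping [LT]).
- The metric is a compactly supported perturbation of one with nonnegative sectional curvature, or $r^{-3}\operatorname{vol}B(x,r)$ decays sufficiently slowly (Chau and Martens [CM]).

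For general initial data, Lai [La] used the singular Ricci flows of Kleiner and Lott [KL] to construct a smooth flow with $\mathrm{Ric}\ge0$. Its completeness was left open, and this is what we prove.

The argument of [CW] controls the loss of volume by Petrunin's bound $\int_{B(x,r)}\mathrm{Scal}\le Cr$. Hao and Zhu [HZ] and Xu [Xu] recently showed that this bound is false under $\mathrm{Ric}\ge0$. We therefore need a different mechanism.

### Spacetimes and bad worldlines

A *Ricci flow spacetime* [KL] over $[0,T)$ is a four-manifold with a time function $\mathfrak t$, a vector field $\partial_{\mathfrak t}$ with $\partial_{\mathfrak t}\mathfrak t=1$, and a smooth family of metrics $g_t$ on the slices $M_t=\mathfrak t^{-1}(t)$ satisfying $\mathcal L_{\partial_{\mathfrak t}}g=-2\mathrm{Ric}$. Its boundary is $M_0$. The maximal integral curves of $\partial_{\mathfrak t}$ are the *worldlines*. A worldline is *bad* if it does not reach back to time $0$.

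We call a spacetime *admissible* if its slices are complete and connected with $\mathrm{Ric}\ge0$, and some worldline is defined on all of $[0,T)$.

**Lai's theorem** ([La, Theorem 1.3 and the remark following it; proved in §8]). *Let $(M,g_0)$ be a complete connected orientable three-manifold with $\mathrm{Ric}\ge0$. There are $T\in(0,\infty]$ and an admissible spacetime over $[0,T)$ with initial slice $(M,g_0)$. If $T<\infty$, then $\limsup_{t\uparrow T}|\mathrm{Rm}|=\infty$ along the worldline of every point of $M$.*

In an admissible spacetime the worldlines identify $M_s$ with an open subset of $M_t$ for $s<t$ (Lemma 2.3). Lai's flow is the restriction of $g_t$ to $M_0$. It is incomplete exactly when bad worldlines enter from spatial infinity.

Kleiner and Lott's approach is to construct the spacetime first and then control its bad worldlines. We follow it, using the following estimate.

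**Theorem B.** *There is a universal $\varepsilon>0$ such that the following holds in every admissible spacetime. If $x\in M_s$, $r>0$, $s\le t<T$ and*
$$t-s\le\varepsilon\,\frac{\operatorname{vol}_{g_s}B_s(x,r)}{r},$$
*then $d_t(x,y)>r/2$ whenever $d_s(x,y)=r$. Consequently $B_t(x,r/2)\subset B_s(x,r)$.*

**Theorem C.** *An admissible spacetime with noncompact initial slice has no bad worldlines.*

Theorem B applies in particular to every complete three-dimensional Ricci flow with $\mathrm{Ric}\ge0$. Its time scale is optimal up to the constant. On the Bryant soliton, both $\operatorname{vol}B(x,r)/r$ and the time needed to halve a large distance $r$ from the tip are comparable to $r$.

### Idea of the proof

By Gauss–Bonnet, the least area needed to separate neighbourhoods of two connected sets decreases at a bounded rate, up to diffusion in the radius (§4). The underlying identity comes from Hamilton's isoperimetric estimates [Ha].

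If a distance collapses too fast, a long curve is squeezed into a small ball. The area estimate then forces this ball to have an unexpectedly large ratio of volume to radius. Measured against that ratio, distances must collapse even faster at the smaller scale. Iterating contradicts smoothness (§5).

## 2. Preliminaries

The letters $c,C$ denote positive universal constants, which may change from line to line. We write $|\Omega|$ for volume, $P(\Omega;U)$ for the perimeter of $\Omega$ in $U$, and $P(\Omega)$ for total perimeter. The open $a$-neighbourhood of $E$ is $N(E,a)$. Put
$$V(x,r)=|B(x,r)|,\qquad W(x,r)=V(x,r)/r .$$

### A fixed metric

Let $M^3$ be complete and connected with $\mathrm{Ric}\ge0$. We use the Bishop–Gromov inequalities $V(x,r)\le\frac{4\pi}3r^3$ and $V(x,R)\le(R/r)^3V(x,r)$, for $r\le R$, without comment. They imply the Calabi–Yau estimate
$$W(x,r)\le C\,W(x,R)\qquad\text{for } r\le R\le4\operatorname{diam}M.\tag{2.1}$$
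This is trivial if $r\ge R/20$. Otherwise choose $q$ with $d(x,q)=R':=R/10$. Then
$$V(x,r)\le V(q,R'+r)-V(q,R'-r)\le\frac{6r}{R'}V(q,R'+r)\le\frac{60r}{R}V(x,R).$$

The Sobolev–Poincaré inequality for $\mathrm{Ric}\ge 0$ [MS] gives, for every ball $B=B(x,r)$ and every measurable $\Omega$,
$$\left(\frac{\min\{|B\cap\Omega|,|B\setminus\Omega|\}}{|B|}\right)^{2/3}\le C\,\frac{P(\Omega;B)}{W(x,r)}.\tag{2.2}$$

**Lemma 2.1.** *Let $0<\theta\le\frac12$ and $\rho\le R\le4\operatorname{diam}M$. If $|B(z,\rho)\cap\Omega|\ge\theta V(z,\rho)$ and $|B(z,R)\setminus\Omega|\ge\theta V(z,R)$, then*
$$P(\Omega;B(z,R))\ge c\,\theta^{2/3}\,W(z,\rho).$$

*Proof.* By continuity there is $r\in[\rho,R]$ with $|B(z,r)\cap\Omega|/V(z,r)\in[\theta,1-\theta]$. Apply (2.2) to $B(z,r)$, and then (2.1). ∎

For almost every pair $(u,v)$ there is a unique unit-speed minimizing geodesic $\gamma$ from $u$ to $v$. Put $I(u,v)=\int_\gamma\mathrm{Ric}(\gamma',\gamma')$. The next lemma is an integrated relative of the distance estimates of Perelman and Bamler [Ba].

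**Lemma 2.2.** *Every ball $B=B(x,r)$ satisfies $\int_B\int_B d(u,v)\,I(u,v)\,du\,dv\le C|B|^2$.*

*Proof.* Write $\ell=d(u,v)$ and $Q(u,v)=\ell^{-2}\int_0^\ell a^2\,\mathrm{Ric}(\gamma'(a),\gamma'(a))\,da$. Since $a^2+(\ell-a)^2\ge\ell^2/2$, we have $I(u,v)\le2Q(u,v)+2Q(v,u)$.

Let $J$ be the volume density in polar coordinates about $u$. The index inequality, applied to linearly scaled parallel fields, gives $J'/J\le2/\ell-Q$. So for $L$ up to the cut distance,
$$\int_0^L\ell\, Q\,J\,d\ell\le\int_0^L(2J-\ell J')\,d\ell=3\int_0^LJ\,d\ell-LJ(L)\le3\int_0^LJ\,d\ell .$$
Hence $\int_Bd(u,v)Q(u,v)\,dv\le3V(u,2r)\le C|B|$ for $u\in B$. Integrate in $u$ and use symmetry. ∎

### Admissible spacetimes

A subscript $t$ refers to $(M_t,g_t)$, and $\mu_t$ is its volume measure. We denote a point and its worldline by the same letter.

**Lemma 2.3.** *In an admissible spacetime the following hold.*

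1. *If $x$ is defined on $[s,t]$ and $R<\infty$, then $\bigcup_{\sigma\in[s,t]}B_\sigma(x,R)$ is relatively compact in the spacetime.*
2. *The distance $d_\sigma(u,v)$ is locally Lipschitz in $\sigma$. Where its derivative exists, it equals $-\int_\gamma\mathrm{Ric}(\gamma',\gamma')$ for every minimizing geodesic $\gamma$ from $u$ to $v$.*
3. *Every worldline extends forward up to time $T$. Thus $M_s$ is an open subset of $M_t$ for $s\le t$, and on it $d_t\le d_s$ and $\mu_t\le\mu_s$. A compact subset of $M_t$ lies in $M_\sigma$ for all $\sigma$ near $t$.*
4. *If $u\in M_{\sigma_0}$ and the worldline $v$ has domain $(\sigma_0,T)$, then $d_\sigma(u,v)\to\infty$ as $\sigma\downarrow\sigma_0$.*

*Proof.* The compact ball $\bar B_\tau(x,10R)$ can be flowed along $\partial_{\mathfrak t}$ to all times near $\tau$. On it, $g_\sigma\le e^{K|\sigma-\sigma'|}g_{\sigma'}$ for some $K$ and all $\sigma,\sigma'$ near $\tau$. For $\sigma$ close to $\tau$, a curve in $M_\sigma$ from $x$ of length at most $5R$ therefore stays in the flowed ball. This gives (1) and the Lipschitz property.

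The derivative formula holds because the $g_\sigma$-length of $\gamma$ is a smooth upper bound for $d_\sigma(u,v)$, with equality at the given time. In particular, distances are nonincreasing.

By (1), a worldline cannot end while it stays at bounded distance from a worldline that is defined at the end time. This gives (3) and (4). ∎

## 3. Least-area separating surfaces

Let $M^3$ be complete and connected with $\mathrm{Ric}\ge0$. Let $E,F$ be nonempty compact connected sets, and let $a,b>0$ satisfy $a+b<d(E,F)$. Define
$$\mathcal A(E,F;a,b)=\inf\{P(\Omega):\ N(E,a)\subset\Omega\subset M\setminus N(F,b)\},$$
and $\mathcal A(E,F;\rho)=\mathcal A(E,F;\rho,\rho)$. Competitors may be unbounded. The infimum is finite by the coarea formula, and it is nondecreasing in $E$, $a$ and $b$.

**Lemma 3.1.** *The infimum is attained by a connected open set $\Omega$ with compact $C^{1,1}$ boundary $\Sigma$. The surface $\Sigma$ has at most two components, and only one if $M$ is simply connected.*

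*Proof.* A minimizer $\Omega$ exists by local compactness in $BV$ and lower semicontinuity. Write $O=N(E,a)$ and $O'=N(F,b)$. The constants $\Lambda,K$ below may depend on all the data.

*Almost minimality.* For some small $\delta>0$, each of $O,O'$ is a countable union of smooth geodesic balls $B$ of radius $\delta$. On such a ball, with centre $z$, the field $\nabla(d(z,\cdot)^2/2\delta)$ has length at most $1$, equals the normal on $\partial B$, and has divergence at most $\Lambda$. So for any set $G$ of finite perimeter,
$$P(G\cup B)-P(G)\le P(B)-P(G\cap B)\le\Lambda|B\setminus G|.$$
Adding the balls one at a time and using lower semicontinuity gives $P(G\cup O)\le P(G)+\Lambda|O\setminus G|$. Taking complements gives $P(G\setminus O')\le P(G)+\Lambda|O'\cap G|$. Since $(G\cup O)\setminus O'$ is a competitor,
$$P(\Omega)\le P(G)+\Lambda|G\triangle\Omega|\qquad\text{for all }G.$$
By the regularity theory for almost minimizers ([Ta]; see also [Ma, Part III]), $\Omega$ can be taken open with $C^{1,\alpha}$ boundary $\Sigma$. Its weak mean curvature is bounded by $\Lambda$, and vanishes off the contact set $\Sigma\cap(\bar O\cup\bar O')$. Thus $\Sigma$ is locally $W^{2,p}$ for all $p<\infty$, and smooth off the contact set.

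*$C^{1,1}$ regularity.* This is the usual argument for obstacle problems. Near a contact point write $\Sigma$ as the graph of a function $w$, with the obstacle below it. Then $a^{ij}w_{ij}=f$, where $a^{ij}$ is uniformly elliptic and $C^\alpha$, and $f$ is bounded. Off the contact set, $f$ agrees with a fixed $C^\alpha$ function.

Let $y_0$ be a contact point and $l$ the affine function tangent to $w$ at $y_0$. A ball of radius $\delta$ in the obstacle touches $\Sigma$ there, so $w-l\ge-K|y-y_0|^2$. Apply the Harnack inequality [GiT, Theorems 9.20 and 9.22] to $w-l+K\varrho^2$ on discs of radius $\varrho$ about $y_0$. This gives $|w-l|\le K'|y-y_0|^2$, with $K'$ independent of $y_0$.

This bounds $D^2w$ almost everywhere on the contact set. At a point at distance $\varrho>0$ from the contact set, take a nearest contact point $y_0$. The interior Schauder estimate for $w-l$ on the disc of radius $\varrho$ about the given point bounds $D^2w$ independently of $\varrho$. Hence $w\in W^{2,\infty}$ locally.

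*Compactness.* Suppose $y\in\Sigma$ and $B(y,R)$ misses $O\cup O'$. Put $V=V(y,R)$ and $m(r)=|\Omega\cap B(y,r)|>0$. Comparison with $\Omega\setminus B(y,r)$ gives $P(\Omega\cap B(y,r))\le2m'(r)$ for almost every $r<R$.

If $m(R)\le V/2$, then (2.2) on $B(y,R)$ yields $(m/V)^{2/3}\le CRm'/V$. Integrating gives $m(R)\ge cV$, so this lower bound holds in all cases. The same argument applies to the complement of $\Omega$. By (2.2) again,
$$P(\Omega;B(y,R))\ge cW(y,R).$$

If $\Sigma$ were unbounded, fix $e\in E$ and choose $y_i\in\Sigma$ with $\ell_i=d(e,y_i)$ tending rapidly to infinity. The balls $B(y_i,\ell_i/2)$ are then disjoint and miss $O\cup O'$. By (2.1), each carries perimeter at least $cW(e,\ell_i)\ge cW(e,1)$. This contradicts $P(\Omega)<\infty$.

*Components.* Both $O$ and $O'$ are connected. Deleting a component of $\Omega$ that misses $O$ would lower the perimeter. So would filling in a component of $M\setminus\bar\Omega$ that misses $O'$. Hence $\Omega$ and $M\setminus\bar\Omega$ are connected.

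If $\Sigma$ has $k$ components, it follows that $\pi_1(M)$ surjects onto the free group of rank $k-1$. Finitely generated subgroups of $\pi_1(M)$ have polynomial growth [Mi], so $k\le2$. If $\pi_1(M)$ is trivial, then $k=1$. ∎

## 4. Separating area under Ricci flow

We now work in an admissible spacetime.

**Proposition 4.1.** *Let $s\le t$, and let $E,F\subset M_s$ be nonempty compact connected sets with $d_t(E,F)>4\rho$. Then*
$$e^{-\pi^2(t-s)/\rho^2}\mathcal A_s(E,F;\rho)\le\mathcal A_t(E,F;2\rho)+8\pi k\,(t-s),$$
*where $k=2$ in general, and $k=1$ if all slices are simply connected.*

*Proof.* On $[0,\rho]\times[s,t]$ define
$$\Phi(a,\tau)=\mathcal A_\tau(E,F;\rho+a,2\rho-a).$$

This function is lower semicontinuous. Indeed, let $(a_i,\tau_i)\to(a,\tau)$ with $\Phi(a_i,\tau_i)$ convergent, and take minimizers $\Omega_i$. The metrics $g_{\tau_i}$ converge smoothly to $g_\tau$ on compact subsets of $M_\tau$. So a subsequence of the $\Omega_i$ converges in $L^1_{\rm loc}(M_\tau)$ to a set of perimeter at most $\lim\Phi(a_i,\tau_i)$. Each point of $N_\tau(E,\rho+a)$ lies in $N_{\tau_i}(E,\rho+a_i)$ for large $i$, and likewise for $F$. Hence the limit is a competitor, up to a null set.

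Fix $D>8\pi k$ and put
$$\beta(a,\tau)=\mathcal A_s(E,F;\rho)\,e^{-\pi^2(\tau-s)/\rho^2}\sin(\pi a/\rho)-D(\tau-s).$$
Then $(\partial_\tau-\partial_a^2)\beta=-D$, and $\Phi\ge\beta$ when $\tau=s$ or $a\in\{0,\rho\}$. We claim that $\Phi\ge\beta$ everywhere. Evaluating at $(\rho/2,t)$ and letting $D\downarrow8\pi k$ then proves the proposition.

If the claim fails, $\Phi-\beta$ has a negative minimum at some $(a_0,\tau_0)$ with $0<a_0<\rho$ and $\tau_0>s$. Let $\Omega$ be the minimizer given by Lemma 3.1 at $(a_0,\tau_0)$, with boundary $\Sigma$ and outer normal $\nu$. Let $\delta$ be the signed $g_{\tau_0}$-distance to $\Sigma$, negative in $\Omega$.

The function $\delta$ is $1$-Lipschitz, is at most $-(\rho+a_0)$ on $E$, and is at least $2\rho-a_0$ on $F$. So for small $|\xi|$, the set $\{\delta<\xi\}$ is a competitor for $\Phi(a_0+\xi,\tau_0)$. Neighbourhoods of $E$ and $F$ are smaller at earlier times. Hence $\{\delta<\xi\}\cap M_\tau$ is a competitor for $\Phi(a_0+\xi,\tau)$ when $\tau\le\tau_0$.

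The boundary of this set lies in the image of the Lipschitz map $y\mapsto\exp^{g_{\tau_0}}_y(\xi\nu(y))$, $y\in\Sigma$. Since $\Sigma$ is compact, the image lies in $M_\tau$ for $\tau$ near $\tau_0$. Let $A(\xi,\tau)$ be the $g_\tau$-area of this map. For $(\xi,\tau)$ near $(0,\tau_0)$ with $\tau\le\tau_0$, we obtain
$$A(\xi,\tau)\ge\Phi(a_0+\xi,\tau),$$
with equality at $(0,\tau_0)$.

The second fundamental form $\mathrm{II}$ of $\Sigma$ is bounded. So $A$ is smooth near $(0,\tau_0)$ and can be differentiated under the integral sign. The function $A(\xi,\tau)-\beta(a_0+\xi,\tau)$, restricted to $\tau\le\tau_0$, has a local minimum at $(0,\tau_0)$. Therefore
$$(\partial_\tau-\partial_\xi^2)A(0,\tau_0)\le-D.\tag{4.1}$$

On the other hand, the Ricci flow equation and the second variation formula give, at $(0,\tau_0)$,
$$\partial_\tau A=-\int_\Sigma\big(\mathrm{Scal}-\mathrm{Ric}(\nu,\nu)\big),\qquad \partial_\xi^2A=\int_\Sigma\big(H^2-|\mathrm{II}|^2-\mathrm{Ric}(\nu,\nu)\big).$$
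By the Gauss equation and Gauss–Bonnet,
$$(\partial_\tau-\partial_\xi^2)A=-\int_\Sigma\big(\mathrm{Scal}-2\mathrm{Ric}(\nu,\nu)+H^2-|\mathrm{II}|^2\big)=-4\pi\chi(\Sigma)\ge-8\pi k.$$
The second equality extends to $C^{1,1}$ surfaces by smooth approximation in $C^1\cap W^{2,2}$. This contradicts (4.1). ∎

**Corollary 4.2.** *Let $s\le t$, and let $E,F\subset M_s$ be nonempty, compact and connected. If $E\subset B_t(p,4\rho)$ and $d_t(p,F)\ge10\rho$, then*
$$e^{-\pi^2(t-s)/\rho^2}\mathcal A_s(E,F;\rho)\le C\,W_t(p,\rho)+8\pi k\,(t-s).$$

*Proof.* Each ball $B_t(p,r)$ with $6\rho<r<7\rho$ is a competitor for $\mathcal A_t(E,F;2\rho)$. By the coarea formula, one of them has perimeter at most $V_t(p,7\rho)/\rho\le343\,W_t(p,\rho)$. ∎

## 5. Proof of Theorem B

Let $\lambda\in(0,\frac1{100})$ be a small universal constant, to be fixed below, and put $\varepsilon=\lambda^{11}$. In this section $c$ and $C$ are independent of $\lambda$.

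A *fast contraction of scale $r$* is a quadruple $(x,y,s,t)$ with $x,y\in M_s$ and
$$d_s(x,y)=r,\qquad d_t(x,y)=r/2,\qquad 0<t-s\le\varepsilon W_s(x,r).$$
We must show that none exists. This suffices because of the following observation.

> $(*)$ Let $0\le t-s\le\varepsilon W_s(x,r)$. Suppose there is no fast contraction $(x,y,s,t')$ of scale $r$ with $t'\le t$. Then $d_t(x,y)>r/2$ whenever $d_s(x,y)=r$, and $B_t(x,r/2)\subset B_s(x,r)$.

The first conclusion follows from continuity in time. For the second, $\bar B_s(x,r)$ is compact, so the boundary of $B_s(x,r)$ in $M_t$ lies in $\{d_s(x,\cdot)=r\}$. The connected set $B_t(x,r/2)$ contains $x$ and misses this boundary.

**Proposition 5.1.** *If $\lambda$ is small enough, every fast contraction $(x,y,s,t)$ of scale $r$ gives rise to a fast contraction $(x',y',s',t')$ of scale $2\lambda r$, with $x'\in\{x,y\}$ and $[s',t']\subset[s,t]$.*

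*Proof.* Rescale parabolically so that $r=1$, and suppose that no such $(x',y',s',t')$ exists. Put $U_\tau=V_\tau(x,1)$. Then
$$t-s\le\varepsilon U_s\le C\lambda^{11}\le\lambda^2,\qquad \tfrac12\le d_\tau(x,y)\le1\quad\text{for }\tau\in[s,t].$$
In particular, the exponential factor in Corollary 4.2 is at least $e^{-\pi^2}$ whenever $\rho\ge\lambda$.

**Step 1. Volumes do not drop much.** We claim that
$$U_\sigma\le CU_\tau\qquad\text{for }s\le\sigma\le\tau\le t.\tag{5.1}$$

Take $E=\{x\}$, $F=\bar B_\sigma(y,\frac1{10})$ and $\rho=\frac1{25}$. Then $d_\tau(x,F)\ge\frac25=10\rho$. The set $F$ occupies a definite fraction of $B_\sigma(x,2)$. So Lemma 2.1, with radii $\rho$ and $2$, gives $\mathcal A_\sigma(E,F;\rho)\ge cU_\sigma$. Corollary 4.2 now yields
$$U_\sigma\le CU_\tau+C\varepsilon U_s.$$
Taking $\sigma=s$ and absorbing the last term gives $U_s\le CU_\tau$. Substituting this back proves (5.1).

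For $p\in\{x,y\}$ we have $B_\tau(x,1)\subset B_\tau(p,2)$, so $V_\tau(p,\lambda)\ge(\lambda/2)^3U_\tau$. Hence, for small $\lambda$ and $s\le\sigma\le\tau\le t$,
$$\lambda^4U_\sigma\le\tfrac14V_\tau(p,\lambda),\qquad W_\tau(p,2\lambda)\ge c\lambda^2U_s.\tag{5.2}$$

**Step 2. Most distances barely change.** Let $S=B_s(x,2)$. For $u\in S$, set $d_\sigma(u,v)=\infty$ if $v\notin M_\sigma$. For $\tau\in[s,t]$ define
$$X_\tau(u)=\{v\in B_\tau(u,1):\ d_s(u,v)>d_\tau(u,v)+\lambda\}.$$
Call $u\in S$ *$\tau$-good* if $\mu_\tau(X_\tau(u))\le\lambda^4U_\tau$. Every point of $S$ is $s$-good. We claim that
$$\mu_\tau\{u\in S:\ u\text{ is not }\tau\text{-good}\}\le\lambda^4U_\tau.\tag{5.3}$$

For $(u,v)\in S\times M_\tau$, put $f_\sigma(u,v)=\min\{d_\sigma(u,v)^2,4\}$. By Lemma 2.3(2) and (4), this is a nonincreasing Lipschitz function of $\sigma\in[s,\tau]$, even when $v\notin M_s$. If $v\in X_\tau(u)$, then $f_s-f_\tau\ge\lambda^2$.

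The derivative $\partial_\sigma f_\sigma$ vanishes unless $d_\sigma(u,v)\le2$. In that case both points lie in $B_\sigma(x,4)$. Using Fubini's theorem, $\mu_\tau\le\mu_\sigma$, Lemma 2.2 and (5.1), we get
$$\begin{aligned}
\lambda^2\int_S\mu_\tau(X_\tau(u))\,d\mu_\tau(u)
&\le\int_s^\tau\iint_{B_\sigma(x,4)^2}2\,d_\sigma\, I_\sigma\;d\mu_\sigma\,d\mu_\sigma\,d\sigma\\
&\le C(\tau-s)U_\tau^2\le C\lambda^{11}U_\tau^2 .
\end{aligned}$$
For small $\lambda$, the integral over $S$ is therefore at most $\lambda^8U_\tau^2$. Markov's inequality gives (5.3).

**Step 3. Tracking a small ball.** Fix $p\in\{x,y\}$. We record where the bulk of $B_\tau(p,\lambda)$ was located at time $s$. To do so we construct times $s=\tau_0<\tau_1<\cdots\le t$ and points $z_0=p,z_1,\ldots$ of $S$ such that
$$z_j\in B_{\tau_j}(p,\lambda),\qquad z_j\text{ is }\tau_j\text{-good},\qquad d_s(z_j,z_{j+1})\le4\lambda .$$
We stop at the first index $j$ for which $d_s(p,z_j)>\frac1{10}$ or $\tau_j=t$.

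If we have not stopped at $j$, put
$$w_j=W_{\tau_j}(p,2\lambda),\qquad\tau_{j+1}=\min\{t,\ \tau_j+\varepsilon w_j\}.$$
By our assumption and $(*)$ at scale $2\lambda$,
$$B:=B_{\tau_{j+1}}(p,\lambda)\subset B_{\tau_j}(p,2\lambda)\subset B_{\tau_j}(z_j,3\lambda).$$
Every $v\in B\setminus X_{\tau_j}(z_j)$ therefore satisfies $d_s(z_j,v)\le4\lambda$, and in particular lies in $S$.

Since $\mu_{\tau_{j+1}}\le\mu_{\tau_j}$, (5.2) shows that $X_{\tau_j}(z_j)$ covers at most a quarter of the $\mu_{\tau_{j+1}}$-measure of $B$. By (5.2) and (5.3), the points of $S$ that are not $\tau_{j+1}$-good cover at most another quarter. Choose $z_{j+1}$ among the remaining points of $B$.

By (5.2) the $w_j$ are bounded below, so the construction stops at some index $n$. We define $w_n$ by the same formula.

**Step 4. We have $d_s(p,z_n)\le\frac1{10}$.** Suppose instead that $d_s(p,z_n)>\frac1{10}$. All the $z_j$ lie in $B_s(p,\frac18)$.

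Let $q$ be the other point of $\{x,y\}$, and put $F=\bar B_s(q,\frac1{10})$. Let $E_j$ be the curve that joins $z_0,\dots,z_j$ consecutively by fixed minimizing $g_s$-geodesics. Put
$$a_j=\mathcal A_s(E_j,F;\lambda).$$
The sequence $a_j$ is nondecreasing. We first show that
$$a_j\le Cw_j,\qquad w_j\le CW_s(z_j,\lambda).\tag{5.4}$$

Distances decrease in time, so $z_0,\dots,z_j\in B_{\tau_j}(p,\lambda)$ and $E_j\subset B_{\tau_j}(p,3\lambda)$. Also $d_{\tau_j}(p,F)\ge\frac25$. Corollary 4.2 and (5.2) give $a_j\le C(w_j+\varepsilon U_s)\le Cw_j$.

Next, the set $B_{\tau_j}(p,\lambda)\setminus X_{\tau_j}(z_j)$ lies in $B_s(z_j,3\lambda)$. Its $\mu_{\tau_j}$-measure is at least $\frac34V_{\tau_j}(p,\lambda)$. Since $\mu_{\tau_j}\le\mu_s$, this proves the second inequality in (5.4).

We also need a lower bound. Let $z\in B_s(p,\frac18)$ and $0<h\le1$. The set $F$ occupies a definite fraction of $B_s(z,2)$, and $W_s(z,h)\ge ch^2U_s$. By Lemma 2.1 there is a universal $c_1>0$ such that
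$$\Omega\cap F=\emptyset\ \text{ and }\ \mu_s(\Omega\cap B_s(z,h))\ge\tfrac12V_s(z,h)\quad\Longrightarrow\quad P_s(\Omega)\ge c_1h^2U_s.\tag{5.5}$$
Taking $h=\lambda$ gives $a_j\ge c_1\lambda^2U_s$.

From now on let $h=\lambda^{1/4}$; we may assume $4\lambda\le h$. Let $m$ be the first index with $d_s(p,z_m)\ge\frac1{20}$. The key claim is the much stronger bound
$$a_m\ge c_1h^2U_s=c_1\lambda^{1/2}U_s.\tag{5.6}$$

Suppose (5.6) fails. Put $L=\lfloor1/(60h)\rfloor$. For $1\le i\le L$, let $j_i\le m$ be the first index with $d_s(p,z_{j_i})\ge3ih$. Then $3ih\le d_s(p,z_{j_i})<3ih+h$, so the balls $B_s(z_{j_i},h)$ are pairwise disjoint.

Let $\Omega$ be a minimizer for $a_{j_i}$, and let $l<i$. Then $\Omega$ contains $B_s(z_{j_l},\lambda)$. Since $P_s(\Omega)\le a_m<c_1h^2U_s$, (5.5) shows that $\Omega$ contains less than half of $B_s(z_{j_l},h)$. Apply Lemma 2.1 in each of these disjoint balls, and then (5.4):
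$$a_{j_i}\ge c\sum_{l<i}W_s(z_{j_l},\lambda)\ge c_2\sum_{l<i}a_{j_l},$$
where $c_2>0$ is universal. So the partial sums of the $a_{j_i}$ grow geometrically, and
$$(1+c_2)^{L-1}c_1\lambda^2U_s\le\sum_{i\le L}a_{j_i}\le L\,c_1h^2U_s\le c_1U_s.$$
Since $L$ is comparable to $\lambda^{-1/4}$, this is impossible for small $\lambda$. This proves (5.6).

By (5.4), (5.6) and monotonicity, $w_j\ge c\lambda^{1/2}U_s$ for all $m\le j\le n$. Consecutive points $z_j$ are at most $4\lambda$ apart, so $n-m\ge\frac1{80\lambda}-1$. For $j\le n-2$ we have $\tau_{j+1}<t$, and hence $\tau_{j+1}-\tau_j=\varepsilon w_j$. Therefore
$$\varepsilon U_s\ge t-s\ge\sum_{j=m}^{n-2}\varepsilon w_j\ge c\Big(\frac1{80\lambda}-2\Big)\lambda^{1/2}\,\varepsilon U_s .$$
This is false for small $\lambda$, which completes Step 4.

**Step 5. Conclusion.** By Step 4, the constructions for $p=x$ and $p=y$ both reach time $t$. They give $t$-good points $z\in B_t(x,\lambda)$ and $z'\in B_t(y,\lambda)$ with $d_s(x,z)\le\frac1{10}$ and $d_s(y,z')\le\frac1{10}$.

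By (5.2) there is a point $v\in B_t(y,\lambda)\setminus(X_t(z)\cup X_t(z'))$. We have $d_t(z,v)<\frac12+2\lambda<1$ and $d_t(z',v)<2\lambda$. Hence
$$1=d_s(x,y)\le d_s(x,z)+d_s(z,v)+d_s(v,z')+d_s(z',y)\le\tfrac1{10}+\big(\tfrac12+3\lambda\big)+3\lambda+\tfrac1{10}<1.$$
This contradiction proves the proposition. Only finitely many universal smallness conditions were imposed on $\lambda$. ∎

*Proof of Theorem B.* Suppose there is a fast contraction $(x_0,y_0,s_0,t_0)$ of scale $r_0$. Proposition 5.1 gives fast contractions $(x_i,y_i,s_i,t_i)$ of scales $r_i=(2\lambda)^ir_0$, with nested time intervals and $x_{i+1}\in\{x_i,y_i\}$.

For $\sigma\in[s_i,t_i]$ we have $d_\sigma(x_0,x_i)\le\sum_{l<i}r_l\le2r_0$. So every minimizing $g_\sigma$-geodesic from $x_i$ to $y_i$ lies in $B_\sigma(x_0,4r_0)$. By Lemma 2.3(1), $\mathrm{Ric}\le K$ on these balls, with $K$ independent of $i$ and $\sigma$. Lemma 2.3(2) then gives
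$$\frac12=\frac{d_{t_i}(x_i,y_i)}{d_{s_i}(x_i,y_i)}\ge e^{-K(t_i-s_i)}.$$
But $t_i-s_i\le C\varepsilon r_i^2\to0$, a contradiction. So there are no fast contractions, and $(*)$ finishes the proof. ∎

## 6. Proofs of Theorems C and A

*Proof of Theorem C.* Let $s=\sup\{t:M_t=M_0\}$, and suppose that $s<T$. If $s>0$, every point of $M_s$ belongs to an earlier slice. So in all cases $M_s=M_0$, and $M_s$ is noncompact.

Fix $x\in M_s$. By (2.1), $w:=\inf_{r\ge1}W_s(x,r)>0$. Choose $t\in(s,T)$ with $t-s\le\varepsilon w$. Theorem B gives
$$B_t(x,r/2)\subset B_s(x,r)\subset M_s\qquad\text{for all }r\ge1.$$
Hence $M_t=M_s=M_0$, contradicting the definition of $s$. ∎

For Theorem A we use three further published results.

**(a)** (Liu [Li].) A complete noncompact three-manifold with $\mathrm{Ric}\ge0$ is diffeomorphic to $\mathbb R^3$, or its universal cover is a Riemannian product $Y^2\times\mathbb R$.

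**(b)** (Giesen–Topping [GT], Topping [T1].) A complete simply connected surface $Y$ has a unique complete Ricci flow. It exists until time $\operatorname{area}(Y)/8\pi$ if $Y$ is a sphere, and for all time if $Y$ has infinite area.

**(c)** (Simon–Topping, a special case of [ST1, Lemma 2.1].) For each $v>0$ there are $\hat T,C_0>0$ with the following property. If a complete three-dimensional Ricci flow on $[s,T)$ has $\mathrm{Ric}\ge0$ and $V_s(x,1)\ge v$, then $|\mathrm{Rm}|(x,t)\le C_0/(t-s)$ for $s<t<\min\{T,s+\hat T\}$.

*Proof of Theorem A.* If $g_0$ is flat, take the static flow.

Suppose next that $g_0$ is not flat and its universal cover is $Y\times\mathbb R$. Deck transformations preserve the splitting. By the uniqueness in (b), the product flow descends to a complete flow on $M$. It has $\mathrm{Ric}\ge0$, since complete flows preserve nonnegative scalar curvature [Ch], here applied to $Y$. If $Y$ is noncompact, it has infinite area and the flow exists for all time. If $Y$ is a sphere, then $V_0(x,r)\le2r\operatorname{area}(Y)$, so the flow exists on $[0,T_0)$.

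By (a), we may now assume that $M$ is diffeomorphic to $\mathbb R^3$. Take the spacetime over $[0,T)$ given by Lai's theorem. By Theorem C it equals $M\times[0,T)$. So it is a complete Ricci flow on $M$ with $\mathrm{Ric}\ge0$. It remains to show that $T\ge T_0$, and we may assume $T<\infty$.

Fix $x\in M$ and $r>0$. We have $V_s(x,1)\to0$ as $s\uparrow T$. Otherwise (c), applied at a suitable time $s$ close to $T$, would bound the curvature at $x$ as $t\uparrow T$, contrary to Lai's theorem. Consequently
$$\lim_{t\uparrow T}W_t(x,\rho)=0\qquad\text{for every }\rho>0.\tag{6.1}$$

Next let $b=\lim_{\ell\to\infty}(\ell-d_0(\cdot,\gamma(\ell)))$ be the Busemann function of a $g_0$-ray $\gamma$ from $x$. Then $b(x)=0$, $|\nabla b|=1$ almost everywhere, and $\Delta b\ge0$ weakly. Put $\varphi=\min\{\max\{b+r,0\},2r\}$. For every compactly supported Lipschitz function $\psi\ge0$,
$$0\ge\int\nabla(\psi\varphi)\cdot\nabla b\ge\int_{\{|b|<r\}}\psi-2r\int|\nabla\psi| .$$
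Since $B_0(x,r)\subset\{|b|<r\}$, approximating characteristic functions gives
$$P_0(\Omega)\ge\frac{V_0(x,r)}{2r}\qquad\text{for every bounded }\Omega\supset B_0(x,r).\tag{6.2}$$

Now take $\rho\ge r$ and $t<T$. Since $g_t$ is complete, there is a coordinate sphere $F\subset\mathbb R^3$ enclosing $\bar B_t(x,10\rho)$. The minimizer for $\mathcal A_0(\{x\},F;\rho)$ is connected, contains $B_0(x,\rho)$ and misses $F$. It is therefore bounded. By (6.2) and Corollary 4.2 with $k=1$,
$$e^{-\pi^2t/\rho^2}\,\frac{V_0(x,r)}{2r}\le C\,W_t(x,\rho)+8\pi t .$$
Let $t\uparrow T$, using (6.1), and then let $\rho\to\infty$. This gives $V_0(x,r)/r\le16\pi T$. Since $x$ and $r$ were arbitrary, $T\ge T_0$. ∎
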